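# Decidability of $\mathbb Q_p^{\rm ab}$ and of the perfect hull of $\mathbb F_p((t))$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathbb Q_p^{\rm ab}$, $\mathbb Q_p(\zeta_{p^\infty})$, $\mathbb Q_p(p^{1/p^\infty})$ and the perfect hull of $\mathbb F_p((t))$ have decidable first-order theories. This follows from an Ax–Kochen–Ershov theorem for all perfectoid fields, in which wild ramification enters only through the absolute Galois group. We also prove that the common theory of the fields $L(\zeta_{p^\infty})$, for all finite $L/\mathbb Q_p$, is decidable.

## 1. Introduction

Derakhshan and Macintyre [DM, §9] ask whether the common theory of the adele rings of all number fields is decidable. They locate the obstacle in $p$-adic fields of unbounded ramification and in infinitely ramified henselian fields. The basic infinitely ramified fields are the four in the abstract. The decision problem for the first two was already discussed by Macintyre; see the introduction of [Ka1] for the history.

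The best previous results are the following.

- Kuhlmann [Ku3] proved Ax–Kochen–Ershov principles for tame fields, and Lisinski [Li] proved decidability of tame Hahn fields with $t$ named. Our four fields have defect extensions, so they are not tame.
- Anscombe and Fehm [AF] decided the existential theory of $\mathbb F_p((t))^{\rm perf}$ without a constant for $t$.
- Kartas [Ka1] reduced decidability of the three fields of characteristic $0$ to that of $\mathbb F_p((t))^{\rm perf}$ and $\overline{\mathbb F}_p((t))^{\rm perf}$ with $t$ named. He also showed that the asymptotic theory of the finite extensions of $\mathbb Q_p$ is undecidable if a cross-section is added [Ka2].
- Jahnke–Kartas [JK] and Jahnke–Ketelsen–Vermeulen [JKV] reduced the model theory of such fields to that of the rings $\mathcal O/p$ or $\mathcal O/t$. The decidability of those rings remained open.

To my knowledge, even the existential theories of the four fields (with $t$ named in characteristic $p$) were not known to be decidable.

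We use the language of rings with the relation $|x|\le|y|$.

**Theorem A.** *The following valued fields, and their completions, are decidable.*

1. *$\mathbb Q_p(\zeta_{p^\infty})$, $\mathbb Q_p(p^{1/p^\infty})$, and $L^{\rm ab}$ for every finite extension $L/\mathbb Q_p$.*
2. *$k((t))^{\rm perf}$, with a constant for $t$, for every perfect field $k$ of characteristic $p$ whose theory is decidable.*

Say that a valued field is *of type $k$* if it is perfect, henselian and of rank one, and its completion is perfectoid with tilt the completion of $k((t))^{\rm perf}$.

**Theorem B.** *Let $F$ be of type $k$, where $k$ is finite or $\overline{\mathbb F}_p$. Put $\varpi=p$ if $F$ has characteristic $0$; otherwise name some $\varpi$ with $0<|\varpi|<1$. Let $\Lambda$ be the subring generated by $\varpi$.*

1. *Every formula is equivalent in $F$ to a Boolean combination of formulas $\exists y\,(f(x,y)=0\wedge\vartheta(x,y))$. Here $y$ is a single variable, $f\in\Lambda[x,y]$ is monic in $y$, and $\vartheta$ is quantifier-free.*
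2. *$F$ is decidable if and only if its root set is decidable. The root set is the set of monic $f\in\Lambda[y]$ having a root in $F$.*
3. *Two such fields of characteristic $0$ are elementarily equivalent if and only if they have the same root set.*

The next theorem settles the local problem behind the question of Derakhshan and Macintyre after cyclotomic base change, and gives an adelic consequence.

**Theorem C.**

1. *For each $p$, the common theory of the fields $L(\zeta_{p^\infty})$, where $L$ ranges over the finite extensions of $\mathbb Q_p$, is decidable.*
2. *The restricted product $\prod'_p\mathbb Q_p^{\rm ab}$, taken with respect to the valuation rings, is a decidable ring.*

We do not settle the question for the finite extensions of $\mathbb Q_p$ themselves, nor the decidability of $\mathbb F_p((t))$.

All three theorems follow from a classification theorem, whose terms are defined in §2. Pseudo-perfectoid fields form an elementary class containing all perfectoid fields of residue characteristic $p$. The group $T_F$ is the tame quotient of the absolute Galois group $G_F$. The function $m_F$ counts equivariant homomorphisms from wild inertia to each simple $\mathbb F_p[T_F]$-module.

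**Theorem D.** *Let $F,F'$ be pseudo-perfectoid fields with a common valued subfield $K$, and view $\bar K$ as a common valued subfield of $\bar F$ and $\bar F'$. Let $\psi:RV(\bar F)\to RV(\bar F')$ be an isomorphism over $RV(\bar K)$ that carries $RV(F)$ onto $RV(F')$. Use it to identify $T_F=T_{F'}=T$. Suppose that*

- *(i) $m_F=m_{F'}$;*
- *(ii) $G_F$ and $G_{F'}$ have the same image in $G_K\times T$.*

*Then $F\equiv_KF'$.*

Conversely, if $F\equiv_KF'$, then suitable ultrapowers satisfy these hypotheses, by the Keisler–Shelah theorem.

**Method.** We first choose a homomorphism of Galois groups and then realize it by a field embedding. This follows the treatment of pseudo-algebraically closed fields by Jarden–Kiehne and Cherlin–van den Dries–Macintyre (see [FJ]). The possible embeddings of a function field in one variable form an intersection of nested discs. The Galois group acts on this set nonlinearly, and we need a fixed point. We find one by averaging, using almost purity. Related averaging arguments occur in Coates–Greenberg [CG] for formal groups and in Temkin's descent of discs over deeply ramified fields [Te, §3].

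## 2. Pseudo-perfectoid fields

Valuations have arbitrary rank and are written multiplicatively. The residue characteristic is $p$. We write $\mathcal O_K$, $\mathfrak m_K$, $k_K$, $\Gamma_K$ for the valuation ring, maximal ideal, residue field and value group, and put $G_K=\operatorname{Aut}(\bar K/K)$.

Let $RV(K)=K^\times/(1+\mathfrak m_K)$, with quotient map $rv$. It is an extension of $\Gamma_K$ by $k_K^\times$. An *embedding* of such groups is a homomorphism inducing a field embedding of residue fields and an order embedding of value groups. A field embedding $\iota$ *induces* $\psi$ if $rv(\iota x)=\psi(rv\,x)$ for all $x\neq0$ in its domain. Such an $\iota$ preserves the valuation.

### Ramification theory

Let $K$ be henselian. The wild inertia group $P_K$ is the kernel of the action of $G_K$ on $RV(\bar K)$, and $T_K=G_K/P_K$. We use these standard facts [EP, Ch. 5].

- $P_K$ is a pro-$p$ group.
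- For finite Galois $L/K$, the image of $P_K$ in $\operatorname{Gal}(L/K)$ is the *ramification group*, that is, the kernel of the action on $RV(L)$.
- There is an exact sequence
$$1\to\operatorname{Hom}(\Gamma_{\bar K}/\Gamma_K,\overline{\mathbb F}_p^\times)\to T_K\to G_{k_K}\to1,\tag{1}$$
in which a character $\chi$ acts on $RV(\bar K)$ by $x\mapsto\chi(|x|)x$.

Fields of characteristic $p$ have $p$-cohomological dimension at most $1$ [Se, II.2.2], so $\operatorname{cd}_pT_K\le1$.

**Lemma 2.1.** *Let $K$ be henselian.*

*(a) If $\Omega$ is an algebraically closed valued field, every embedding $RV(K)\to RV(\Omega)$ extends to $RV(\bar K)$. The group $T_K$ permutes the extensions simply transitively.*

*(b) If $k_K$ is perfect and $\Gamma_K$ is $p$-divisible, then $RV(\bar K)^{T_K}=RV(K)$.*

*Proof.* (a) Extend the residue field embedding to $k_{\bar K}$. This defines the map on $k_{\bar K}^\times\cdot RV(K)$. It extends to $RV(\bar K)$ because $RV(\Omega)$ is divisible. The extension preserves the order, since $\Gamma_{\bar K}$ is the divisible hull of $\Gamma_K$. After adjusting by $T_K$, two extensions agree on $k_{\bar K}$. They then differ by a character as in (1).

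(b) By (1), the value of an invariant element lies in $\Gamma_K$. After division by an element of $RV(K)$ it becomes an invariant element of $k_{\bar K}^\times$, which lies in $k_K^\times$. ∎

In particular $T_K=\operatorname{Aut}(RV(\bar K)/RV(K))$. This explains the identification in Theorem D.

### The class of fields

**Definition 2.2.** A nontrivially valued field $F$ is *pseudo-perfectoid* if it is henselian and perfect, $k_F$ is perfect, $\Gamma_F$ is $p$-divisible, and:

- **(P1)** for every Galois extension $L/F$ of finite degree $n$ and every $\theta<1$ in $\Gamma_F$, there are $e_1,\dots,e_n\in\mathcal O_L$ with $|\det(\sigma e_i)_{\sigma,i}|>\theta$;
- **(P2)** $\operatorname{cd}_pG_F\le1$.

For a finite simple $\mathbb F_p[T_F]$-module $N$, let
$$m_F(N)=|\operatorname{Hom}_{G_F}(P_F,N)|\in\{1,2,\dots,\infty\}$$
be the number of continuous equivariant homomorphisms. Call $F$ *wildly free* if $m_F(N)=\infty$ for all $N$.

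Since $\Gamma_F$ is $p$-divisible,
$$\text{for each }s>1\text{ in }\Gamma_{\bar F}\text{ there is }\delta\in\Gamma_F\text{ with }1<\delta\le s.\tag{2}$$

**Lemma 2.3.** *Let $F$ be pseudo-perfectoid and $L/F$ finite Galois. Let $a_\sigma\in\bar F$, for $\sigma\in\operatorname{Gal}(L/F)$, satisfy $\max|a_\sigma|=1$. For each $\theta<1$ in $\Gamma_{\bar F}$ there is $e\in\mathcal O_L$ with $|\sum_\sigma a_\sigma\sigma(e)|>\theta$.*

*Proof.* By (2) and (P1), choose the $e_i$ so that $d=\det(\sigma e_i)$ has $|d|>\theta$. By Cramer's rule, each $da_\sigma$ is an $\mathcal O_L$-linear combination of the sums $\sum_\tau a_\tau\tau(e_i)$. So one of these sums has absolute value at least $|d|$. ∎

A finite Galois extension of a henselian field $F$, with its automorphisms, is coded by a tuple from $F$. Its valuation is definable through the norm, and hence so is its ramification group. This has three consequences.

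**(F1)** If $E\prec F$, then $G_F\to G_E$ and $P_F\to P_E$ are onto.

**(F2)** The condition $m_F(N)\ge j$ is first order in a code for a Galois extension $L$ splitting $N$. Indeed, $H^2(T_F,N)=0$, so by inflation–restriction every equivariant homomorphism $P_F\to N$ extends to a cocycle on $G_F$. Any $j$ of them therefore factor through the ramification group of a Galois extension of degree at most $[L:F]\,|N|^j$.

**(F3)** The pseudo-perfectoid fields, and the wildly free ones among them, are recursively axiomatizable, uniformly in $p$. Here we use that (P2) is equivalent to weak solvability of all finite embedding problems with $p$-group kernel [Se, I.3.4].

**Proposition 2.4.** *A perfect henselian field $F$ of rank one with perfectoid completion is pseudo-perfectoid. If it is of type $k$ for a perfect field $k$, it is wildly free.*

*Proof.* Completion does not change the pair $(G_F,P_F)$, and (P1) descends from the completion by density. So assume that $F$ is perfectoid.

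In characteristic $p$, (P2) is automatic. For (P1), take an $F$-basis $e_i\in\mathcal O_L$ of $L$ and replace it by $e_i^{1/p^j}$. This replaces the nonzero determinant by its $p^j$-th root.

In characteristic $0$ we use [Sc, Lemma 3.4 and Theorem 3.7]. Tilting is an equivalence on finite extensions. There is a functorial multiplicative map $\sharp:L^\flat\to L$ that identifies the value groups and induces a ring isomorphism $\mathcal O_{L^\flat}/\varpi^\flat\cong\mathcal O_L/p$, where $|\varpi^\flat|=|p|$. This transfers (P1) from $F^\flat$ to $F$. It also identifies the groups $RV$ equivariantly, so $(G_F,P_F)\cong(G_{F^\flat},P_{F^\flat})$. This gives (P2).

For the last assertion it suffices to treat the pair $(G_K,P_K)$ for $K=k((t))$. Let $N$ be split by a finite tame Galois extension $L/K$. By Galois descent, $N\otimes_{\mathbb F_p}L$ has a nonzero invariant element $y$. Let $y_1\in L$ be a nonzero coordinate of $y$, and put $\wp(x)=x^p-x$.

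For each $n$, solve $(1\otimes\wp)x=t^{-n}y$ in $N\otimes K^{\rm sep}$. The cocycle $\sigma\mapsto\sigma x-x$ restricts to an equivariant homomorphism $P_K\to N$. One coordinate of this homomorphism is the Artin–Schreier character of $t^{-n}y_1$ over $K^{\rm tame}$.

For infinitely many $n$, the order of $t^{-n}y_1$ is negative and not divisible by $p$ in the value group $\mathbb Z_{(p)}$ of $K^{\rm tame}$. The difference of two such elements has the same property, so it is not in $\wp(K^{\rm tame})$. Thus we obtain infinitely many distinct homomorphisms. ∎

## 3. The embedding theorem

### Algebraic functions on an open disc

Let $\Omega$ be an algebraically closed valued field with valuation ring $\mathcal O$ and maximal ideal $\mathfrak m$. Let $H$ be the henselization of $\mathcal O[X]$ at $(\mathfrak m,X)$. It is a domain, since $\mathcal O[X]$ is normal, and it is algebraic over $\mathcal O[X]$.

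We have $H/X^nH=\mathcal O[X]/(X^n)$, so elements of $H$ have Taylor series in $\mathcal O[[X]]$. For $x\in\mathfrak m$ we have $H/(X-x)=\mathcal O$. Thus $X-x$ is prime, and elements of $\Omega H=\Omega\otimes_{\mathcal O}H$ can be evaluated at $x$.

**Lemma 3.1.**

*(a) Every nonzero $h\in\Omega H$ has the form $\kappa\varepsilon\prod_{i=1}^d(X-x_i)$, with $\kappa\in\Omega^\times$, $\varepsilon\in H^\times$ and $x_i\in\mathfrak m$.*

*(b) If $h\in H$ and $|h(0)|<|h'(0)|^2$, then $h$ has exactly one zero $x$ with $|x|<|h'(0)|$.*

*Proof.* Call an element of $H$ *primitive* if one of its Taylor coefficients is a unit. We first show that a nonzero $h\in H$ is a constant times a primitive element.

There is a Noetherian local subring $R$, dominated by $\mathcal O$, such that $h$ comes from an element $h_R$ of the henselization $H_R$ of $R[X]$ at $(\mathfrak m_R,X)$. Let $I\subseteq R^h$ be the ideal generated by the Taylor coefficients of $h_R$. Then $h_R\in IH_R+X^nH_R$ for all $n$. By Krull's intersection theorem, $h_R\in IH_R$. The ideal $I\mathcal O$ is finitely generated, so it is generated by one Taylor coefficient $\kappa$ of $h$. Hence $h/\kappa$ lies in $H$ and is primitive.

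(a) We may assume $h\in H$. Being algebraic over $\mathcal O[X]$, it satisfies $hg=Q$ for some $g\in H$ and some nonzero $Q\in\mathcal O[X]$. Factoring $Q$ over $\Omega$ shows that $Q$ has the required form. Cancel each prime factor $X-x_i$ of $Q$ from $h$ or from $g$. This reduces us to the case where $hg$ is constant.

Write $h=\kappa h_0$ and $g=\kappa'g_0$ with $h_0,g_0$ primitive. Then $h_0g_0$ is constant. It is also primitive, because $k_\Omega[[X]]$ is a domain. So it is a unit, and $h_0$ is a unit.

(b) Put $a=h'(0)$. Then $a^{-2}h(aX)$ lies in $H$, and its Taylor series is congruent to $X$ modulo $(\mathfrak m,X^2)$. In its factorization (a) we must have $d=1$. ∎

### Function fields in one variable

**Fact 3.2 (Kuhlmann).** *Let $C$ be an algebraically closed valued field. Let $L$ be the henselization of a finitely generated valued extension of $C$ of transcendence degree one. Then $L$ is a finite unramified extension of $C(z)^h$ for some $z\in L$.*

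If $L/C$ is immediate, this is henselian rationality [Ku2, Theorem 1.3], and $L=C(z)^h$. Otherwise choose $z$ so that $|z|$ generates $\Gamma_L/\Gamma_C\cong\mathbb Z$, or so that its residue is a separating element of $k_L/k_C$. The generalized stability theorem [Ku1, Theorem 1.1] says that $L/C(z)^h$ has no defect, which gives the assertion.

### Equivariant embeddings

**Theorem 3.3.** *Let $F$ be a $\lambda$-saturated pseudo-perfectoid field, with $\lambda$ uncountable, and put $G=G_F$. Let $A$ be an algebraically closed valued field of cardinality less than $\lambda$. Suppose that $G$ acts on $A$ by automorphisms preserving $|\cdot|$, with open stabilizers. Let $\psi:RV(A)\to RV(\bar F)$ be an equivariant embedding, and let $C\subseteq A$ be a $G$-stable algebraically closed subfield.*

*Then every equivariant embedding $C\to\bar F$ inducing $\psi$ extends to an equivariant embedding $A\to\bar F$ inducing $\psi$.*

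*Proof.* Put $\Omega=\bar F$, and identify $C$ with its image.

**Step 1: reduction to one variable.** The field $A$ is algebraic over $A^G$. So if $C\ne A$, there is $a\in A^G\setminus C$, and $\overline{C(a)}$ is $G$-stable. By Zorn's lemma we may assume that $A/C$ has transcendence degree one.

The image of $x\in A$ must lie in the finite extension of $F$ fixed by the stabilizer of $x$. It is therefore coded by a tuple from $F$. The requirements on these tuples form a partial type with fewer than $\lambda$ variables and parameters. By saturation, it suffices to embed each finitely generated $G$-stable extension of $C$ in $A$.

Let $L\subseteq A$ be the henselization of such an extension, with $L\ne C$. It is $G$-stable. Choose $z$ as in Fact 3.2. We will use the universal property of unramified extensions:

$(\dagger)$ A local homomorphism from $\mathcal O_{C(z)}$ to a henselian local ring, together with a compatible embedding of $k_L$ in its residue field, extends uniquely to $\mathcal O_L$.

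**Step 2: the embeddings form an intersection of discs.** For $c\in C$ let
$$D_c=\{u\in\Omega:\ rv(u-c)=\psi(rv(z-c))\},\qquad D=\bigcap_{c\in C}D_c.$$
Each $D_c$ is an open disc, of radius $r_c=|\psi(rv(z-c))|$.

If $|z-c'|\le|z-c|$, there is no cancellation in the sum $z-c=(z-c')+(c'-c)$. The class $rv$ of such a sum is determined by the classes of its terms, in a way that $\psi$ respects. Hence $D_{c'}\subseteq D_c$.

Rational functions over $C$ factor into linear terms. So for $u\in D$, the substitution $z\mapsto u$ is an embedding $C(z)\to\Omega$ inducing $\psi$. By $(\dagger)$ and $L^\times=C(z)^\times\mathcal O_L^\times$, it extends uniquely to an embedding $\iota_u:L\to\Omega$ inducing $\psi$. Every $C$-embedding of $L$ inducing $\psi$ arises in this way.

The group $G$ acts on these embeddings by $\iota\mapsto\sigma\iota\sigma^{-1}$. The corresponding action on $D$ is
$$\sigma*u=\sigma\big(\iota_u(\sigma^{-1}z)\big).$$
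We must find a fixed point.

**Step 3: a point with finite orbit.** Let $U\subseteq G$ be an open normal subgroup fixing $z$. Put $F_1=\Omega^U$ and $\Delta=G/U$. For $\sigma\in U$ we have $\sigma D_c=D_{\sigma c}$ and $|z-\sigma c|=|z-c|$. Hence $\sigma D_c=D_c$.

Each $D_c$ meets $F_1$. To see this, take $y\in D_c\setminus F_1$ and a finite Galois extension $F_2/F$ containing $F_1(y)$. Then $s=\max_{\sigma\in U}|\sigma y-y|$ is less than $r_c$. By Lemma 2.3 there is $e\in\mathcal O_{F_2}$ with $|\operatorname{Tr}e|>s/r_c$, where $\operatorname{Tr}$ is the trace from $F_2$ to $F_1$. The element $\operatorname{Tr}(ey)/\operatorname{Tr}(e)\in F_1$ has distance at most $s/|\operatorname{Tr}e|<r_c$ from $y$.

Since the discs are nested, saturation gives $u_0\in D\cap F_1$. For $\sigma\in U$ we have $\sigma*u=\sigma u$. So the $*$-orbit of $u_0$ is finite and lies in $D\cap F_1$. Put
$$r=\max_\sigma|\sigma*u_0-u_0|.$$
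If $r=0$ we are done. Otherwise $r\in\Gamma_{F_1}$ and $r<r_c$ for all $c$. By (2) and saturation, there is $b\in F_1$ with $r<|b|\le r_c$ for all $c$. Then $u_0+b\mathfrak m\subseteq D$. Put $\theta=r/|b|<1$.

**Step 4: the action is nearly affine.** Substitute $z\mapsto u_0+bX$. Since $|b|\le|u_0-c|$ for all $c$, every $f\in C(z)^\times$ goes to $\iota_{u_0}(f)$ times an element of $1+XH$. By $(\dagger)$ we obtain an embedding $\Theta:L\to\Omega H$. By the uniqueness in $(\dagger)$,
$$\Theta(f)(x)=\iota_{u_0+bx}(f)\qquad(f\in L,\ x\in\mathfrak m).$$
For $\sigma\in\Delta$ put $g_\sigma=\Theta(\sigma z)$. For $u=u_0+bx$ and any representative $\sigma\in G$,
$$g_\sigma(x)=\sigma(\sigma^{-1}*u).\tag{3}$$
In particular $g_\sigma$ is injective on $\mathfrak m$.

Let $\partial=d/dz$ on the separable algebraic extension $L$ of $C(z)$, and put $\beta_\sigma=\partial(\sigma z)$. The $C$-derivations of $L$ form a one-dimensional space, and $\sigma\partial\sigma^{-1}$ sends $\sigma z$ to $1$. Therefore $\partial=\beta_\sigma\cdot\sigma\partial\sigma^{-1}$. It follows that $\beta_\sigma\ne0$ and $\beta_{\sigma\tau}=\beta_\sigma\,\sigma(\beta_\tau)$.

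Thus $\sigma\mapsto|\beta_\sigma|$ is a homomorphism from the finite group $\Delta$ to an ordered group, so $|\beta_\sigma|=1$. The map $\Theta$ carries $\partial$ to $b^{-1}d/dX$. Hence $|g_\sigma'(0)|=|b|$.

So $g_\sigma-g_\sigma(0)$ has a simple zero at $0$ and no other zero in $\mathfrak m$. By Lemma 3.1(a) and (3),
$$h_\sigma:=\frac{g_\sigma-\sigma u_0}{b}=h_\sigma(0)+\varepsilon_\sigma X,\qquad\varepsilon_\sigma\in H^\times,\quad|h_\sigma(0)|\le\theta.$$
Using (3) again, for $u=u_0+bx$ we get
$$|\sigma^{-1}*u-u_0|=|b\,h_\sigma(x)|\le|b|\max(\theta,|x|).\tag{4}$$

**Step 5: an invariant equation.** By Lemma 2.3, choose $e\in\mathcal O_{F_1}$ so that $a=\sum_{\sigma\in\Delta}\varepsilon_\sigma(0)\sigma(e)$ satisfies $|a|^2>\theta$. Put
$$w=\sum_{\sigma\in\Delta}\sigma(e)h_\sigma\in H.$$
Then $w'(0)=a$ and $|w(0)|\le\theta<|a|^2$. For $u=u_0+bx$, the value $b\,w(x)$ equals
$$W(u)=\sum_{\sigma\in\Delta}\sigma(e)\big(\iota_u(\sigma z)-\sigma u_0\big).$$
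By Lemma 3.1(b), $W$ has exactly one zero in the disc $|u-u_0|<|ab|$.

This disc is stable under $*$, by (4) and $\theta<|a|$. Since $\iota_{\tau*u}=\tau\iota_u\tau^{-1}$, reindexing the sum gives $W(\tau*u)=\tau W(u)$ for all $\tau\in G$. So the unique zero is a fixed point. ∎

## 4. The Ax–Kochen–Ershov theorem

The group theory we need is a counting argument in the style of Gaschütz.

**Lemma 4.1.** *Let $F$ be pseudo-perfectoid. Let $N\subseteq R$ be normal $p$-subgroups of a finite group $B$. Let $\alpha:G_F\to B/N$ be an epimorphism with $\alpha(P_F)=R/N$. Suppose that $|\operatorname{Hom}_B(R,S)|\le m_F(S)$ for every simple $\mathbb F_p[B/R]$-module $S$. Then $\alpha$ lifts to an epimorphism $\gamma:G_F\to B$ with $\gamma(P_F)=R$.*

*Proof.* The hypotheses pass to the quotient of $B$ by a normal subgroup contained in $N$. By induction we may assume that $N$ is minimal normal. Then $N$ is central in $R$ and is a simple $\mathbb F_p[B/R]$-module.

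By (P2) there is a lift $\gamma_0$ of $\alpha$. Multiplying it by a cocycle $G_F\to N$ gives another lift. Every element of $\operatorname{Hom}_{G_F}(P_F,N)$ extends to a cocycle, as in (F2). So the lifts have at least $m_F(N)$ distinct restrictions to $P_F$.

For any lift $\gamma$ we have $\gamma(P_F)N=R$. The subgroup $\gamma(P_F)$ is normalized by $\gamma(G_F)$ and centralized by $N$, so it is normal in $B$. Hence either $\gamma(P_F)=R$ or $R=N\times\gamma(P_F)$.

In the second case, $\gamma|_{P_F}$ is determined by the complement $\gamma(P_F)$. It is therefore determined by the projection $R\to N$, a nonzero element of $\operatorname{Hom}_B(R,N)$. There are fewer than $m_F(N)$ such elements. So the first case occurs, and then $\gamma$ is onto. ∎

### Proof of Theorem D

**Saturation.** Fix an uncountable $\lambda>|K|$. Take an ultrapower of $(\bar F,F,\bar F',F',\psi)$ in which $F^*$ and $F'^*$ are $\lambda$-saturated. By Lemma 2.1(a), $\psi^*$ identifies the groups $RV$ of their algebraic closures. We check that the hypotheses persist.

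A finite tame Galois extension of $F^*$ is an ultraproduct of tame Galois extensions $L_i/F$. Let $L_i'/F'$ correspond to $L_i$ under $T_F=T_{F'}$. By Lemma 2.1(b), $\psi$ identifies $RV(L_i)$ with $RV(L_i')$, compatibly with the faithful Galois actions. So the two ultraproducts correspond under $\psi^*$, and (i) persists by (F2) and Łoś's theorem.

By (F1), $G_{F^*}$ maps onto $G_F\times_{T_F}T_{F^*}$. Its image in $G_K\times T_{F^*}$ is therefore the preimage of the image of $G_F$ in $G_K\times T_F$. The same holds for $F'$, so (ii) persists. We may thus assume that $F$ and $F'$ are $\lambda$-saturated.

**Back and forth.** Consider subfields $K_1\subseteq F$ and $K_1'\subseteq F'$ of cardinality less than $\lambda$. Call an isomorphism $\phi:\bar K_1\to\bar K_1'$ *good* if it induces $\psi$, carries $K_1$ onto $K_1'$, and identifies the images of $G_F$ and $G_{F'}$ in $G_{K_1}\times T$.

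The identity of $\bar K$ is good. By symmetry, it suffices to extend a good map so that its domain contains a given $a\in F$. We rename so that the given map is the identity of $\bar K$.

Choose $E\prec F$ with $K(a)\subseteq E$ and $|E|<\lambda$. Let $J\subseteq P_E$ be the kernel of $G_E\to G_K\times T_E$. By (F1), the image of $G_F$ in $G_K\times T_E$ is $G_E/J$. So (ii) gives an epimorphism
$$\delta:G_{F'}\to G_E/J.$$
The groups $P_F$ and $P_{F'}$ have the same image in $G_K\times T$, namely the intersection of the common image with $G_K\times1$. Hence $\delta(P_{F'})=P_E/J$.

Let $B$ be a finite quotient of $G_E$, and let $R$ and $N$ be the images of $P_E$ and $J$. For a simple $\mathbb F_p[B/R]$-module $S$, (F1) and (i) give
$$|\operatorname{Hom}_B(R,S)|\le m_F(S)=m_{F'}(S).$$
By Lemma 4.1, the map $G_{F'}\to B/N$ has a lift to $B$ that sends $P_{F'}$ onto $R$.

These lifts can be chosen compatibly. Let $L_B/F'$ be the extension cut out by $G_{F'}\to B/N$. A lift amounts to a Galois extension $M_B/F'$ with group $B$ and ramification group $R$, together with an equivariant embedding $L_B\to M_B$. A lift for $B$ gives lifts for all quotients of $B$. So the first-order conditions saying that the $M_B$ form a compatible direct system are finitely satisfiable. Realize them by saturation, and embed the direct limit in $\bar F'$ over $\bigcup L_B$. We obtain an epimorphism
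$$\rho:G_{F'}\to G_E\quad\text{lifting }\delta,\qquad\rho(P_{F'})=P_E.$$

Let $G_{F'}$ act on $\bar E$ through $\rho$. Since $\rho$ lifts $\delta$, both the inclusion $\bar K\to\bar F'$ and the restriction of $\psi$ to $RV(\bar E)$ are equivariant. Theorem 3.3 gives an equivariant embedding $\iota:\bar E\to\bar F'$ over $\bar K$ inducing $\psi$.

Equivariance gives $\iota(E)\subseteq F'$, and it identifies the restriction map $G_{F'}\to G_{\iota(E)}$ with $\rho$. Both $G_F$ and $G_{F'}$ now have image $G_E\times_{T_E}T$ in $G_E\times T$. So $\iota$ is good. ∎

### A form with residue field and value group

Call a henselian subfield $K\subseteq F$ *admissible* if:

- $k_K$ is relatively separably closed in $k_F$;
- $\Gamma_F/\Gamma_K$ has no torsion prime to $p$;
- $P_F\to P_K$ is onto.

By (1), the first two conditions make $T_F\to T_K$ onto. The third makes $G_F\to G_K\times_{T_K}T_F$ onto. By (F1), $K$ remains admissible in elementary extensions of $F$.

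**Corollary 4.2.** *Let $F,F'$ be wildly free pseudo-perfectoid fields with a common admissible subfield $K$. If $k_F\equiv_{k_K}k_{F'}$ and $\Gamma_F\equiv_{\Gamma_K}\Gamma_{F'}$, then $F\equiv_KF'$.*

*Proof.* After taking ultrapowers, we may assume that the fields are $\aleph_1$-saturated and that there are isomorphisms $\alpha:k_F\to k_{F'}$ over $k_K$ and $\beta:\Gamma_F\to\Gamma_{F'}$ over $\Gamma_K$.

The groups $RV(F)$ and $RV(F')$ are uniquely $p$-divisible. So $\alpha$ and the identity of $RV(K)$ define a homomorphism to $RV(F')$ from the $p$-divisible hull $S$ of $k_F^\times\cdot RV(K)$. The obstruction to extending it to $RV(F)$, compatibly with $\beta$, lies in $\operatorname{Ext}^1(RV(F)/S,k_{F'}^\times)$. This group vanishes, because $RV(F)/S$ is torsion-free and an $\aleph_1$-saturated abelian group is pure-injective.

We obtain an isomorphism $RV(F)\to RV(F')$ over $RV(K)$. Extend it to the algebraic closures by Lemma 2.1. On $RV(\bar K)$ the extension differs from the inclusion by an element of $T_K$. We remove this difference by lifting that element to $T_F$. Both images in (ii) now equal $G_K\times_{T_K}T$, so Theorem D applies. ∎

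## 5. Quantifier elimination and decidability

The ordered group $(\mathbb Z[1/p],+,<,1)$ is decidable. It eliminates quantifiers after adding predicates for divisibility by each integer [RZ, We].

### Proof of Theorem B

The pointed value group $(\Gamma_F,|\varpi|)$, written additively, is $(\mathbb Z[1/p],e)$ for a positive integer $e$ prime to $p$. Let $\Sigma$ be the theory of wildly free pseudo-perfectoid fields with the same characteristic as $F$, with residue field elementarily equivalent to $k$, and with pointed value group elementarily equivalent to $(\mathbb Z[1/p],e)$. It is recursively axiomatized, and $F\models\Sigma$ by Proposition 2.4.

*Claim. If $F'\models\Sigma$, every relatively algebraically closed subfield $K$ containing $\varpi$ is admissible.*

The field $K$ is henselian. By Hensel's lemma, $k_K$ is relatively separably closed in $k_{F'}$. So $k\subseteq k_K$, and $k_{F'}$ either equals $k_K$ or is algebraically closed.

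Suppose that $|a|=|b|^\ell$ with $a\in K^\times$, $b\in F'$ and $\ell\ne p$ prime. After multiplying $a$ by a unit of $K$, we may assume that the residue of $a/b^\ell$ is an $\ell$-th power. Then $a$ is an $\ell$-th power in $F'$, and hence in $K$. So $\Gamma_{F'}/\Gamma_K$ has no torsion prime to $p$.

In particular $\Gamma_K$ contains $\gamma=|\varpi|^{1/e}$, which generates $\Gamma_{F'}/\Gamma_{F'}^n$ for every $n$. By (1), $T_{F'}\to T_K$ is injective. Since $G_{F'}\to G_K$ is onto, so is $P_{F'}\to P_K$. This proves the claim.

Now use quantifier elimination for the value group and, when $k=\overline{\mathbb F}_p$, for the residue field. Corollary 4.2 gives:

$(\ddagger)$ A valued field isomorphism over $\Lambda$ between relatively algebraically closed subfields of models of $\Sigma$ is an elementary map.

(1) Suppose that tuples $a,a'$ in models of $\Sigma$ satisfy the same formulas of the stated form. These include the quantifier-free formulas, so the two tuples generate the same valued field $K_0$. Let $K,K'$ be its relative algebraic closures in the two models.

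A finite separable subextension of $K/K_0$ has a generator whose minimal polynomial lies in $\Lambda[a][y]$. A quantifier-free formula distinguishes its valuation from the finitely many other extensions of the valuation of $K_0$. So this subextension embeds in $K'$ as a valued field.

By compactness and perfectness, $K$ embeds in $K'$ over $K_0$. By symmetry the embedding is an isomorphism. By $(\ddagger)$, $a$ and $a'$ have the same type. Compactness now gives (1).

(2) If two models of $\Sigma$ have the same root set, the relative algebraic closures of $\operatorname{Frac}\Lambda$ in them are isomorphic over $\Lambda$, by Ax's lemma [FJ, Lemma 20.6.3]. These fields are not separably closed, since $\gamma$ has no $\ell$-th root for $\ell\neq p$. By F. K. Schmidt's theorem [EP, §4.4], such a field has at most one henselian valuation of rank one. So the isomorphism preserves valuations.

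By $(\ddagger)$, $\Sigma$ together with a description of the root set is complete. This proves (2).

(3) As in (2), the root set determines the valued field $K=F\cap\overline{\mathbb Q}$. This determines $k=k_K$ and $\Gamma_F$, which is the $p$-divisible hull of $\Gamma_K$. So it determines $\Sigma$, and (3) follows. ∎

### Proof of Theorem A

A perfect henselian field of rank one is algebraically closed in its completion. So completion does not change root sets.

(1) The first two fields are of type $\mathbb F_p$, and $L^{\rm ab}$ is of type $\overline{\mathbb F}_p$. This is the theory of the field of norms [Wi], applied to the cyclotomic, Kummer and Lubin–Tate towers; see also [Ka1]. By Theorem B it suffices to decide their root sets. We reduce this to the theories of $\mathbb Q_p$ and $L$, which are decidable [AK]. Let $f$ have degree $d$.

- The polynomial $f$ has a root in $L^{\rm ab}$ exactly when one of its irreducible factors over $L$ defines an abelian extension. This is a first-order statement about $L$.

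- A subfield of $\mathbb Q_p(\zeta_{p^\infty})$ of degree at most $d$ over $\mathbb Q_p$ is fixed by $(\mathbb Z_p^\times)^{d!}$. It therefore lies in $\mathbb Q_p(\zeta_{p^n})$, where $n=\operatorname{ord}_p(d!)+2$.

- Put $\pi_n=p^{1/p^n}$ and $K_n=\mathbb Q_p(\pi_n)$. Every $p$-power root of unity in $K_n$ is $\pm1$. For odd $p$ this follows from degrees. For $p=2$, if $\sqrt{-1}\in K_n\setminus K_{n-1}$, the uniformizer $-\pi_{n-1}$ would be a square in $K_{n-1}$. Now if $M$ is an intermediate field with $[K_n:M]=m$, the norm of $\pi_n$ to $M$ is $\pm\pi_n^m$. So $M$ is one of the $K_j$. Hence any root of $f$ in $\bigcup K_n$ lies in $K_d$.

The resulting algorithm for $\mathbb Q_p^{\rm ab}$ is uniform in $p$.

(2) First let $k=\mathbb F_p$. Write a monic irreducible $f\in\mathbb F_p[t][y]$ as $g(y^{p^j})$ with $g$ separable. Then $f$ has a root in $\mathbb F_p((t))^{\rm perf}$ if and only if $g$ has one in $\mathbb F_p[[t]]$. By Hensel's lemma this can be tested modulo $t^{2s+1}$, where $s$ is the order of the discriminant of $g$. So Theorem B applies.

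For general $k$, consider the following axioms.

- The field is wildly free and pseudo-perfectoid, of characteristic $p$.
- Its residue field is elementarily equivalent to $k$, and its value group, pointed by $|t|$, is elementarily equivalent to $(\mathbb Z[1/p],1)$.
- For each monic $f\in\mathbb F_p[t][y]$, the ramification group of the splitting field of $f$ has the same order as it has over $\mathbb F_p((t))^{\rm perf}$.

These axioms are recursive, by the case just treated. They hold in $k((t))^{\rm perf}$ and its completion, because base change from $\mathbb F_p((t))$ to $k((t))$ preserves ramification indices.

In a model $F$, put $k_0=F\cap\overline{\mathbb F}_p$. By Hensel's lemma it maps isomorphically onto the algebraic part of $k_F$. The perfect hull $K$ of $k_0(t)^h$ is admissible, since the last axiom scheme makes $P_F\to P_K$ onto.

Given two models, an isomorphism between ultrapowers of their residue fields identifies their fields $k_0$ by an elementary map. It thus identifies their fields $K$. By Corollary 4.2 the axioms are complete, so the theory is decidable. ∎

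## 6. Proof of Theorem C

(1) Let $K=\mathbb Q^h(\zeta_{p^\infty})$, where $\mathbb Q^h$ is the $p$-adic henselization. By Theorem B, $K\equiv\mathbb Q_p(\zeta_{p^\infty})$. The assertion that some extension of degree $n$ satisfies a given sentence is itself a sentence about the base field. We may therefore work with the finite extensions of $K$. By Theorem A, the sentences that fail in some such extension are recursively enumerable. It remains to axiomatize the common theory recursively.

Let $\Sigma$ be the theory of wildly free pseudo-perfectoid fields of characteristic $0$ such that:

- the field contains all $p$-power roots of unity;
- the value group is elementarily equivalent to $\mathbb Z[1/p]$;
- the residue field satisfies the common theory of the finite fields of characteristic $p$.

This theory is recursively axiomatizable, by [Ax]. Each finite extension of $K$ is of type $\mathbb F_q$ for some $q$, so it satisfies $\Sigma$. We show that every model $F$ of $\Sigma$ is elementarily equivalent to an ultraproduct of finite extensions of $K$. We may assume that $F$ is $\aleph_1$-saturated. It contains $K$.

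*Matching the tame data.* Put $\pi=\zeta_p-1$. Then $RV(K)=\mathbb F_p^\times\times rv(\pi)^{\mathbb Z[1/p]}$. By pure-injectivity, $RV(F)\cong k_F^\times\times\Gamma_F$. Write $rv(\pi)=(c,\gamma)$.

Choose finite fields with nonzero elements $(\mathbb F_{q_i},c_i)$ whose theories converge to that of $(k_F,c)$. Choose positive integers $e_i$, prime to $p$, such that the theories of $(\mathbb Z[1/p],e_i)$ converge to that of $(\Gamma_F,\gamma)$. Let $[c_i]$ be the Teichmüller lift of $c_i$, and put
$$L_i=K\big(\zeta_{q_i-1},(\pi/[c_i])^{1/e_i}\big).$$
Then $RV(L_i)\cong\mathbb F_{q_i}^\times\times\mathbb Z[1/p]$, with $rv(\pi)=(c_i,e_i)$.

Let $F_0$ be a nonprincipal ultraproduct of the $L_i$. After replacing $F$ and $F_0$ by ultrapowers, we have $RV(F)\cong RV(F_0)$ over $RV(K)$. Extend this to an isomorphism $\psi$ for the algebraic closures. By Lemma 2.1, we can choose the embedding $\bar K\to\bar F$ so that $\psi$ fixes $RV(\bar K)$. Write $T=T_F=T_{F_0}$. By (1), $T$ is topologically generated by two elements.

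*Matching the image of the Galois group.* Each $L_i/K$ is tame, so $P_{F_0}\to P_K$ is onto. Thus the image of $G_{F_0}$ in $G_K\times T$ is all of $G_K\times_{T_K}T$. It contains the image $Q$ of $G_F$.

Write $Q$ as the intersection of a decreasing sequence of open subgroups $Q_j$ of this fibre product, for $j\ge1$. Let $F_j/F_0$ be the corresponding finite extensions. Each $F_j$ is an ultraproduct of finite extensions of $K$. Since $Q_j$ maps onto $T$, Lemma 2.1(b) gives $RV(F_j)=RV(F_0)$.

Let $F'$ be a nonprincipal ultraproduct of the $F_j$, and let $F^*$ be the corresponding ultrapower of $F$. The ultrapower of $\psi$ identifies their groups $RV$, and those of their algebraic closures. Both tame quotients still equal $T$, because $T$ has only finitely many open subgroups of each index.

In each finite quotient of $G_K\times_{T_K}T$, the image of $G_{F'}$ is that of $Q_j$ for large $j$. So $G_{F'}$ has image $Q$, as does $G_{F^*}$. Both fields are wildly free. Theorem D gives $F\equiv F^*\equiv F'$, as required.

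(2) By the Feferman–Vaught theorem for restricted products ([FV], [DM, Theorems 5.1 and 6.1]), it suffices to compute, for each sentence $\varphi$ of valued fields, the cardinality of $\{p:\mathbb Q_p^{\rm ab}\models\varphi\}$.

Consider the theory of henselian fields with algebraically closed residue field of characteristic $0$ and densely ordered value group $\Gamma$, such that $\Gamma^n$ is dense and of index $n$ for every $n$. It is complete, by [AK] and [RZ]. The field $\mathbb Q_p^{\rm ab}$ has residue field $\overline{\mathbb F}_p$ and value group isomorphic to $\mathbb Z[1/p]$. So each axiom holds in $\mathbb Q_p^{\rm ab}$ for all $p$ beyond a computable bound.

A proof of $\varphi$ or of $\neg\varphi$ from these axioms therefore decides $\varphi$ for all $p$ beyond a computable bound. Theorem A, which is uniform in $p$, handles the remaining primes. ∎
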